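\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\cS{\mathcal S}
\newcommand\cX{\mathcal X}
\newcommand\cF{\mathcal F}
\newcommand\cK{\mathcal K}
\newcommand\eps{\varepsilon}
\newcommand\hmu{\widehat\mu}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[Large deviations of Lyapunov exponents]{Large deviations of Lyapunov
exponents\\ and Anderson localization\\ over hyperbolic systems}
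\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $C^\infty$ linear cocycles over a transitive Anosov diffeomorphism
or an expanding map, equipped with a Gibbs measure. We prove that all their
Lyapunov exponents satisfy exponential large deviation estimates. The dimension
is arbitrary, and neither fiber bunching nor irreducibility is assumed. As an
application, the Schr\"odinger operators obtained by sampling a non-constant
smooth function along the orbits of the cat map or of the doubling map exhibit
Anderson localization at every non-zero coupling.
\end{abstract}

\maketitle

\section*{Introduction}

Products of matrices along the orbits of a uniformly hyperbolic system are
expected to behave like products of independent matrices. In particular, their
growth rates should deviate from the Lyapunov exponents only with exponentially
small probability. This is known for locally constant cocycles and for large
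classes of \emph{fiber-bunched} ones, which are so close to conformal that the
base dominates their projective action \cite{GS,DKP,PP,ADZ2}. Without bunching
the question has, to our knowledge, remained open. We answer it for all smooth
cocycles. Here is a special case.

\begin{theorem*}
Let $f$ be a transitive $C^\infty$ Anosov diffeomorphism of $M$, let $\mu$ be
the equilibrium state of a H\"older potential, and let
$A\colon M\to GL(d,\R)$ be $C^\infty$, with top Lyapunov exponent $\lambda_1$.
For every $\eps>0$ there are $C,c>0$ such that
$$
\mu\Big\{x:\Big|\tfrac1n\log\|A(f^{n-1}x)\cdots A(x)\|-\lambda_1\Big|>\eps\Big\}
\le Ce^{-cn}\qquad(n\ge1).
$$
\end{theorem*}

For Schr\"odinger cocycles, bunching is a smallness condition on the potential.
Bourgain and Schlag \cite{BS} proved localization for potentials generated by
the cat map at small coupling, and the later theorem of Avila, Damanik and Zhang
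\cite{ADZ2} still requires a smooth potential to be small. The estimate above
removes this restriction.

\begin{corollary*}
Let $f$ be a hyperbolic automorphism of $\mathbb T^2$ and let
$v\colon\mathbb T^2\to\R$ be any non-constant $C^\infty$ function. For Lebesgue
almost every $x$, the operator
$$(H_x\psi)(n)=\psi(n+1)+\psi(n-1)+v(f^nx)\psi(n)$$
on $\ell^2(\Z)$ has pure point spectrum, and all its eigenfunctions decay
exponentially.
\end{corollary*}

The proof adapts an idea of Buzzi, Crovisier and Sarig \cite{BCS}. They trace
the loss of a Lyapunov exponent to long excursions of the projective dynamics,
and use high smoothness along unstable manifolds to show that such excursions
are costly. Their cost is measured in entropy. Ours will be measured in
probability.

\section{Main results}

In the whole paper $M$ is a closed connected $C^\infty$ manifold, and
$f\colon M\to M$ is either a transitive $C^\infty$ Anosov diffeomorphism or a
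$C^\infty$ expanding map. The measure $\mu$ is the equilibrium state of a
H\"older potential. This includes the SRB measure and the measure of maximal
entropy.

Let $V\to M$ be a smooth Euclidean vector bundle of rank $d$. A \emph{$C^r$
cocycle} is a family of linear isomorphisms $A(x)\colon V_x\to V_{fx}$ of class
$C^r$ in $x$. Set $A^n(x):=A(f^{n-1}x)\cdots A(x)$, and let $s_1\ge\dots\ge s_d$
denote singular values. The \emph{Lyapunov exponents} are the $\mu$-almost sure
limits $\lambda_i:=\lim_n\frac1n\log s_i(A^n(x))$.

\subsection{The $C^\infty$ case}

\begin{maintheorem}\label{t.A}
Let $A$ be a $C^\infty$ cocycle. For every $\eps>0$ there are $C,c>0$ such that
for all $n\ge1$ and $1\le i\le d$,
$$
\mu\Big\{x:\Big|\tfrac1n\log s_i(A^n(x))-\lambda_i\Big|>\eps\Big\}\le Ce^{-cn}.
$$
\end{maintheorem}

\subsection{The $C^r$ case}
Only finitely many derivatives are needed, but their number depends on the size
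of the cocycle. Fix a Riemannian metric on $M$ and $\theta\in(0,1)$ such that
$|Df\,u|>\theta^{-1}|u|$ for all non-zero unstable vectors $u$. If $f$ is
expanding, every vector is unstable. Put
$$\Lambda(A):=\max_x\max\big(\|A(x)\|,\|A(x)^{-1}\|\big).$$

\begin{maintheorem}\label{t.B}
Let $r\ge1$ be an integer and let $A$ be a $C^r$ cocycle of rank $d$ such that
\begin{equation}\label{e.r}
\Lambda(A)^{4d}\,\theta^r<1.
\end{equation}
For every $\eps>0$ there are $C,c>0$ such that for all $n\ge1$,
$$
\mu\Big\{x:\Big|\tfrac1n\log\|A^n(x)\|-\lambda_1\Big|>\eps\Big\}\le Ce^{-cn}.
$$
\end{maintheorem}

Since $\|\wedge^iA^n\|=s_1(A^n)\cdots s_i(A^n)$, Theorem~\ref{t.A} follows by
applying Theorem~\ref{t.B} to the exterior powers of $A$, with $r$ large.

\subsection{Additional comments}

\subsubsection{The derivative cocycle}
Theorem~\ref{t.A} applies to $A=Df$. Gou\"ezel and Stoyanov \cite{GS} showed
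that exponential large deviations for all exponents imply exponential returns to
Pesin sets. That property therefore holds for every transitive $C^\infty$ Anosov
diffeomorphism and every $\mu$ as above.

\subsubsection{Dependence of the constants}
We do not claim that $C$ and $c$ are locally uniform in $A$. Proofs of
localization usually rely on such uniformity. Ours does not, see
\S\ref{ss.energies}.

\subsection{Applications to Schr\"odinger operators}
Let $v\colon M\to\R$ be $C^\infty$ and define $H_x$ by the formula in the
introduction. It acts on $\ell^2(\Z)$ if $f$ is Anosov. If $f$ is expanding, it
acts on $\ell^2(\{1,2,\dots\})$ with the boundary condition $\psi(0)=0$. Let
$L(E)\ge0$ be the top exponent of the cocycle
$$A_E(x):=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\qquad E\in\R.$$

\begin{maintheorem}\label{t.C}
For $\mu$-almost every $x$ the following holds. For every $E$ with $L(E)>0$,
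every polynomially bounded solution of $H_x\psi=E\psi$ satisfies
$$\limsup_{|n|\to\infty}\tfrac1{|n|}\log|\psi(n)|\le-L(E).$$
In particular, the spectrum of $H_x$ in $\{E:L(E)>0\}$ is pure point.
\end{maintheorem}

The remaining energies are controlled by the following result
\cite[Theorem 1.1]{ADZ1}.

\begin{theorem}[Avila--Damanik--Zhang]\label{t.ADZ}
Consider a subshift of finite type with a fixed point, a fully supported ergodic
measure with local product structure, and a non-constant H\"older sampling
function. Then $\{E:L(E)=0\}$ is discrete.
\end{theorem}

\begin{corollary}\label{c.loc}
Suppose that $v$ is not constant and that some Markov coding of $f$ has a fixed
point. Then for $\mu$-almost every $x$, the operator $H_x$ has pure point
spectrum and all its eigenfunctions decay exponentially.
\end{corollary}

The hypothesis on $f$ holds for expanding circle maps, which are coded by full
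shifts. It also holds for hyperbolic automorphisms of $\mathbb T^2$, whose
Adler--Weiss coding \cite{AW} has a transition matrix with positive trace. This
gives the corollary stated in the introduction.

\begin{proof}
The measure $\mu$ lifts to a Gibbs measure on the coding, and $v$ lifts to a
H\"older function. By Theorem~\ref{t.ADZ}, the set $\{L=0\}$ is countable. In
view of Theorem~\ref{t.C}, it remains to see that a given $E$ with $L(E)=0$ is
almost surely not an eigenvalue.

Consider the points $x$ for which some unit vector $u(x)$ satisfies
$A_E^n(x)u(x)\to0$ as $n\to+\infty$. They form an invariant set, and $u(x)$ is
unique up to sign because $\det A_E=1$. Suppose this set has positive measure,
hence full measure. Then the Birkhoff sums of the bounded function
$\log|A_E(x)u(x)|$ tend to $-\infty$ almost everywhere. By Kesten's theorem
\cite{Kesten}, such a function has negative integral. This contradicts $L(E)=0$.
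\end{proof}

\subsection{Related works}

\paragraph{\it Large deviations.}
For independent matrices the theory goes back to Le Page \cite{LePage}. The work
closest to Theorem~\ref{t.A} is that of Gou\"ezel and Stoyanov \cite{GS}. They
obtain its conclusion for Gibbs measures in several cases, notably when all
exponents coincide, when the cocycle is locally constant, and when it has
holonomies and is either two-dimensional or pinching and twisting. They also
show that it can fail for continuous cocycles. Duarte, Klein and Poletti
\cite{DKP} and Park and Piraino \cite{PP} prove finer statements for typical
fiber-bunched cocycles.

\medskip
\paragraph{\it Localization.}
Chulaevsky and Spencer \cite{CS} proved positivity of $L$ at small coupling.
Bourgain and Schlag \cite{BS} proved localization in that regime, away from the
center and the edges of the spectrum. Avila, Damanik and Zhang obtained
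Theorem~\ref{t.ADZ} without any smallness assumption. In \cite{ADZ2} they proved
uniform large deviations and localization for sampling functions which are
locally constant or have small supremum norm. These works need less smoothness
than we do. Our elimination of resonances in Section~\ref{s.supp} follows the
scheme of \cite{BS}.

\medskip
\paragraph{\it Smoothness and exponents.}
Buzzi, Crovisier and Sarig \cite{BCS} applied Yomdin's theory \cite{Yomdin} in
the projective tangent bundle to compare the discontinuities of entropy and of
Lyapunov exponents on surfaces. See \cite{Buzzi} for an exposition and
\cite{BLT} for higher dimensions. Those works concern the sum of the positive
exponents of $Df$, which for an Anosov map is the integral of a continuous
function. The tame times of Section~\ref{s.rep} are modelled on Burguet's
geometric times \cite{Burguet}. In Section~\ref{s.trap} we pass to the quotient
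by a maximal slow object, a device which for independent matrices is due to
Furstenberg and Kifer \cite{FK} and to Hennion \cite{Hennion}.

\section{A heuristic overview of the proof}

This section is only a guide, and the proofs do not depend on it.

\subsection{The origin of the small norms}
Deviations above $\lambda_1$ are controlled by subadditivity. Deviations below
$\lambda_1$ come from long intervals of time during which a vector stays close
to the slow Oseledets space. In \cite{BCS} such intervals give rise to neutral
blocks. There the cocycle is the derivative, so an unstable curve does not
expand during a neutral block and little entropy is created.

Our cocycle has no influence on the base, and we must find another reason for
these intervals to be rare. The position of the vector is decided by the past,
and that of the slow space by the future. So we push a field of vectors along
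unstable manifolds, and ask how often it can follow the slow space.

\subsection{Smoothness in place of holonomies}
Under fiber bunching, the iterated fields of directions stay in a compact
family. Without it they may oscillate wildly. But the $r$-th order Taylor
remainder of a field of \emph{vectors} is contracted by $\theta^r$ at each step,
and for large $r$ this beats any cocycle. A field can therefore remain
complicated only if the orbit keeps avoiding the places where the field is
large. This has exponentially small probability, so the field returns to a fixed
compact family with exponential tails.

\subsection{Traps}
It may happen that a smooth field of planes lies in the slow space almost
everywhere. We take such a trapped field of maximal dimension. A density point
argument, which uses the compactness just obtained, shows that any larger field
escapes almost surely. The quotient of the larger field by the trapped one then
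grows at rate $\lambda_1$, and a martingale estimate gives the exponential
bound.

\subsection{Organisation of the paper}
\begin{description}
\item[\it Section \ref{s.review}] codings, unstable discs and the slow space.
\item[\it Section \ref{s.rep}] returns of smooth sections to a compact family.
\item[\it Section \ref{s.trap}] trapped fields and growth in the quotient.
\item[\it Section \ref{s.proof}] proof of Theorem~\ref{t.B}.
\item[\it Section \ref{s.supp}] proof of Theorem~\ref{t.C}.
\end{description}

\subsection{Standing notations}
\begin{enumerate}[\quad$\bullet$]
\item $C,c$ are positive constants which may change from line to line.
\item $\D$ is the closed Euclidean unit ball of the unstable dimension.
\item Each vector bundle is embedded smoothly and isometrically in a trivial
bundle $M\times\R^D$. Cocycles are extended by zero on the orthogonal complement,
and so become matrix-valued functions.
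\end{enumerate}

\section{Hyperbolic dynamics and the slow Oseledets space}\label{s.review}

\subsection{Review of Markov codings}
For the facts in this subsection see \cite{Bowen,PU}. A Markov partition
$\{R_a\}$ of small diameter gives a transitive two-sided subshift of finite type
$(\Sigma,\sigma)$ and a H\"older map $\pi\colon\Sigma\to M$ with
$\pi\circ\sigma=f\circ\pi$. If $f$ is expanding, $\pi$ depends only on the
coordinates with index $\ge0$. We have $\mu=\pi_*\hmu$ for a Gibbs measure
$\hmu$.

We write a point of $\Sigma$ as $(\xi,\omega)$, where the \emph{past}
$\xi=(a_n)_{n\le0}$ and the \emph{future} $\omega=(a_n)_{n\ge0}$ share the
symbol $a_0$. Let $\PP$ be the law of $\omega$ under $\hmu$, let
$\PP_a:=\PP(\,\cdot\mid a_0=a)$, and let $\cF_n$ be the $\sigma$-algebra
generated by $a_0,\dots,a_n$. There is $G\ge1$ with the following properties.
\begin{enumerate}[\quad(G1)]
\item Conditionally on $\cF_n$, the law of $\sigma^n\omega$ lies between
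$G^{-1}\PP_{a_n}$ and $G\,\PP_{a_n}$.
\item $\hmu(U\cap U')\le G\,\hmu(U)\hmu(U')$ if $U$ depends only on the
coordinates $\le n$ and $U'$ only on the coordinates $>n$.
\end{enumerate}
Whenever a past $\xi$ is fixed, probabilities and expectations refer to the
choice of $\omega$ with law $\PP_{a_0}$.

\subsection{Unstable discs}
For a fixed past $\xi$, the points $\pi(\xi,\omega)$ fill an unstable slice of
$R_{a_0}$. If the partition is fine enough, there are embeddings
$\iota_\xi\colon\D\to M$, depending continuously on $\xi$ in the $C^\infty$
topology, such that:
\begin{enumerate}[\quad(D1)]
\item $\pi(\xi,\omega)=\iota_\xi(z(\xi,\omega))$ for a continuous map
$z\colon\Sigma\to\frac12\D$. For each $\xi$, the set $Z_\xi$ of all points
$z(\xi,\omega)$ is the closure of its interior.
\item If $\xi'$ is obtained by appending the symbol $a_1$ to $\xi$, there is an
embedding $h\colon\D\to\D$ with $f\circ\iota_\xi\circ h=\iota_{\xi'}$ and
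$h(z(\xi',\sigma\omega))=z(\xi,\omega)$. It satisfies $\|Dh\|\le\theta$, and its
derivatives of each order are bounded independently of $\xi'$.
\end{enumerate}
Indeed, take for $\iota_\xi$ the exponential map of the unstable manifold at a
continuously chosen point of the slice, rescaled by a small factor $\rho$. Then
(D2) holds once the diameter of the partition is much smaller than $\rho$.
The second part of (D1) holds because $R_a$ is the closure of its interior and,
in the Anosov case, is a product in the local product coordinates.

Given $(\xi,\omega)$, we write
$$\xi_n:=\xi a_1\dots a_n,\qquad x_n:=f^n\pi(\xi,\omega),\qquad
z_n:=z(\xi_n,\sigma^n\omega).$$
Let $h_n\colon\D\to\D$ be the composition of the first $n$ maps given by (D2).
Thus $f^n\circ\iota_\xi\circ h_n=\iota_{\xi_n}$ and $h_n(z_n)=z_0$. For every
$r$ there is $C$ such that
\begin{equation}\label{e.h}
\|D^ih_n\|\le C\theta^n\qquad(1\le i\le r).
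\end{equation}
This is clear for $i=1$. If it holds below order $i$, the chain rule shows that
the supremum $b_n$ of $\|D^ih_n\|$ over $\Sigma$ satisfies
$b_n\le\theta b_{n-1}+C\theta^{2n}$. Hence $b_n=O(\theta^n)$.

\subsection{The slow space}
Let $A$ be a $C^1$ cocycle. For every $x\in M$ put
$$\cS(x):=\Big\{u\in V_x:\limsup_n\tfrac1n\log|A^n(x)u|<\lambda_1\Big\}.$$
This is a subspace, and $A(x)\cS(x)=\cS(fx)$.

Call $x$ \emph{regular} if $\frac1n\log s_i(A^n(x))\to\lambda_i$ for all $i$. At
a regular point, $(A^n(x)^*A^n(x))^{1/2n}$ converges to a symmetric operator
with eigenvalues $e^{\lambda_i}$. An eigenvector for $e^{\lambda_i}$ grows at
rate $\lambda_i$, and $\cS(x)$ is the sum of the eigenspaces with
$\lambda_i<\lambda_1$ \cite[\S1]{Ruelle}. In particular $\cS(x)\ne V_x$.
Moreover,
\begin{equation}\label{e.quot}
\lim_n\tfrac1n\log\dist\big(A^n(x)u,A^n(x)\cS(x)\big)=\lambda_1
\qquad\text{for }u\notin\cS(x).
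\end{equation}
To see this, take a basis of eigenvectors and exchange one of the top
eigenvectors for $u$. Up to a constant, $|\det A^n(x)|$ is at most the distance
in \eqref{e.quot} times the product of the norms of the images of the other
$d-1$ vectors. This gives the lower bound, and the upper bound is clear.

We need to know $\cS$ on \emph{every} unstable disc. We use the following form
of \cite[Theorem 4.1]{Ruelle}.

\begin{theorem}[Ruelle]\label{t.ruelle}
Let $(T_n)_{n\ge1}$ be matrices which are bounded together with their inverses,
let $T^n:=T_n\cdots T_1$, and suppose that $(T^{n*}T^n)^{1/2n}$ converges. Fix
$\eta>0$. If $\sup_ne^{\eta n}\|T'_n-T_n\|$ is small enough, then
$(T'^{n*}T'^n)^{1/2n}$ converges to a matrix with the same eigenvalues and
multiplicities. Its eigenspaces tend to those of the first limit as this
supremum tends to zero.
\end{theorem}

\begin{lemma}\label{l.stable}
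For $\PP$-almost every $\omega$ and for every past $\xi$ ending with $a_0$:
\begin{enumerate}[(1)]
\item $\pi(\xi,\omega)$ is regular, and $\cS(\pi(\xi,\omega))$ is continuous in
$\xi$;
\item the forward orbit of $\pi(\xi,\omega)$ equidistributes to $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For almost every $\omega$, at least one point $x$ with future $\omega$ is regular
and equidistributes. Let $x'$ be any other point with this future. For some fixed
$\eta>0$ we have $\dist(f^nx,f^nx')\le Ce^{-2\eta n}\dist(x,x')$, which gives
(2).

Identify the fibers over $f^nx$ and $f^nx'$ by parallel transport for a metric
connection. The cocycle along the two orbits becomes two sequences of matrices
with $\|T_n'-T_n\|\le Ce^{-2\eta n}\dist(x,x')$. After replacing finitely many
$T_n'$ by $T_n$, Theorem~\ref{t.ruelle} applies. This replacement changes
singular values by bounded factors only, so $x'$ is regular. We may now apply
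Theorem~\ref{t.ruelle} at any point with future $\omega$, and this gives the
continuity.
\end{proof}

\subsection{Deviations above the exponent}

\begin{lemma}\label{l.upper}
For every $\eps>0$ there are $C,c>0$ such that
$\mu\{\|A^n\|>e^{(\lambda_1+\eps)n}\}\le Ce^{-cn}$.
\end{lemma}

\begin{proof}
Choose $\ell$ so that $\varphi:=\frac1\ell\log\|A^\ell\|$ has integral less than
$\lambda_1+\eps/2$. By subadditivity,
$\log\|A^n\|\le\sum_{i<n}\varphi\circ f^i+C$. The Birkhoff averages of a
continuous function deviate from its $\mu$-integral by a given amount only with
exponentially small probability \cite{Young}.
\end{proof}

\section{Main reparametrization lemmas}\label{s.rep}

\subsection{Statements}
In this section $B$ is a $C^r$ cocycle on a bundle $U\subset M\times\R^D$. We
write $\Lambda:=\Lambda(B)$ and assume
\begin{equation}\label{e.bunch}
\Lambda^2\theta^r<1.
\end{equation}
A \emph{section over $\xi$} is a map $\gamma\colon\D\to\R^D$ of class
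$C^{r-1,1}$ with $\gamma(z)\in U_{\iota_\xi(z)}$. Its \emph{size} is
$$\|\gamma\|:=\max_{0\le i\le r}\ \operatorname*{ess\,sup}_\D\|D^i\gamma\|.$$
A sequence of bounded size has a subsequence which converges in $C^{r-1}$, and
the size is lower semi-continuous under this convergence.

Given a future $\omega$, the \emph{$n$-th iterate} of $\gamma$ is the section
over $\xi_n$ defined by
$$\gamma_n(z):=B^n\big(\iota_\xi(h_nz)\big)\,\gamma(h_nz).$$
It depends on $\omega$ only through $a_0,\dots,a_n$.

\begin{definition}
A non-zero section is \emph{$K$-tame} if $\|\gamma\|\le K\min_\D|\gamma|$. An
integer $n\ge0$ is a \emph{tame time} if $\gamma_n$ is $K$-tame.
\end{definition}

\begin{proposition}\label{p.tame}
There are $K,C,c>0$ such that the following holds for every past $\xi$ and
every section $\gamma$ over $\xi$.
\begin{enumerate}[(1)]
\item If $\gamma$ vanishes nowhere, there are almost surely infinitely many tame
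times.
\item If $\gamma$ is $K$-tame, then for all $n,t\ge0$ the probability that
$[n,n+t]$ contains no tame time is at most $Ce^{-ct}$.
\end{enumerate}
\end{proposition}

\subsection{Flat sections}
The matrix $B^n\circ\iota_\xi\circ h_n$ is a product of $n$ factors of norm at
most $\Lambda$. The $i$-th factor from the left involves a composition of $i$
maps from (D2). By \eqref{e.h}, its derivatives of orders $1,\dots,r$ are
$O(\theta^i)$. Since $\sum\theta^i<\infty$, the Leibniz rule bounds the $C^r$
norm of the product by $C\Lambda^n$. Therefore
\begin{equation}\label{e.basic}
\|\gamma_n\|\le C\Lambda^n\|\gamma\circ h_n\|\le C_*\Lambda^n\|\gamma\|,
\qquad|\gamma_n(z)|\ge\Lambda^{-n}|\gamma(h_nz)|,
\end{equation}
where $C$ and $C_*\ge1$ do not depend on $n$, $\xi$, $\omega$ or $\gamma$.

The next lemma is where \eqref{e.bunch} is used. It rests on the Taylor
approximation which underlies Yomdin's theory.

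\begin{lemma}\label{l.flat}
There are $n_0\ge1$ and $\kappa\in(0,1)$ with the following property. Call a
section $\gamma$ over $\xi$ \emph{flat} if $|\gamma|\le\kappa\|\gamma\|$ on
$Z_\xi$. If $\gamma$ is flat, then for every future,
$$\|\gamma_{n_0}\|\le e^{-1}\Lambda^{-n_0}\|\gamma\|.$$
\end{lemma}

\begin{proof}
Normalize $\|\gamma\|=1$. Let $Q$ be the Taylor polynomial of $\gamma$ of degree
$r-1$ at $z_0$, and let $J:=\max_{i<r}\|D^i\gamma(z_0)\|$. The set $h_n(\D)$
contains $z_0$ and has diameter at most $2\theta^n$. On this set,
$$\|D^i(\gamma-Q)\|\le C\theta^{(r-i)n}\qquad(0\le i\le r).$$
In any derivative of $(\gamma-Q)\circ h_n$, the term $D^i(\gamma-Q)$ comes with
$i$ derivatives of $h_n$, each of norm $O(\theta^n)$ by \eqref{e.h}. Hence
$\|(\gamma-Q)\circ h_n\|\le C\theta^{rn}$. Also $\|Q\circ h_n\|\le CJ$. By
\eqref{e.basic},
$$\Lambda^n\|\gamma_n\|\le C(\Lambda^2\theta^r)^n+C\Lambda^{2n}J.$$
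Using \eqref{e.bunch}, fix $n=n_0$ so that the first term is at most $1/(2e)$.

It remains to show that $J\to0$ uniformly as $\kappa\to0$. Otherwise there are
sections $\gamma^k$ of size $1$ over pasts $\xi^k$, and futures $\omega^k$, such
that $\sup_{Z_{\xi^k}}|\gamma^k|\to0$ while the corresponding numbers $J$ are
bounded away from zero. Along a subsequence, $(\xi^k,\omega^k)\to(\xi,\omega)$
and $\gamma^k\to\gamma$ in $C^{r-1}$. By continuity of $z$, the limit $\gamma$
vanishes on $Z_\xi$. This set is the closure of its interior, so the derivatives
of $\gamma$ of order less than $r$ vanish on it too. In particular they vanish
at $z(\xi,\omega)$, a contradiction.
\end{proof}

\begin{lemma}\label{l.nonflat}
There are $n_1\ge1$, $K\ge1$ and $p\in(0,1)$ with the following property.
Conditionally on $\cF_n$, if $\gamma_n$ is not flat, then $\gamma_{n+n_1}$ is
$K$-tame with probability at least $p$.
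\end{lemma}

\begin{proof}
Choose $n_1$ with $2\theta^{n_1}\le\kappa/2$. As $\gamma_n$ is not flat, there
is a future $\omega'$ such that $|\gamma_n(y)|>\kappa\|\gamma_n\|$ at
$y:=z(\xi_n,\omega')$. Suppose that $\sigma^n\omega$ agrees with $\omega'$ up to
the coordinate $n_1$. By (G1) this has conditional probability bounded below by
some $p>0$.

In that case the composition of the next $n_1$ maps from (D2) sends $\D$ into
the ball of radius $\kappa/2$ about $y$. There
$|\gamma_n|\ge\kappa\|\gamma_n\|/2$. By \eqref{e.basic}, $\gamma_{n+n_1}$ is
$K$-tame with $K:=2C_*\Lambda^{2n_1}/\kappa$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.tame}}
Let $\gamma$ vanish nowhere, and set
$$\rho_n:=\log\frac{\|\gamma_n\|}{|\gamma_n(z_n)|}\ge0.$$
By \eqref{e.basic}, we always have $\rho_{n+n_0}\le\rho_n+C_0$, where
$C_0:=\log(C_*\Lambda^{2n_0})$. If $\gamma_n$ is flat, Lemma~\ref{l.flat} gives
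$\rho_{n+n_0}\le\rho_n-1$.

Let $q$ be an integer with $q\ge2\log(\|\gamma\|/\min|\gamma|)$, so that
$\rho_0\le q/2$. Suppose that exactly $q'$ of the sections
$\gamma_0,\gamma_{n_0},\dots,\gamma_{(q-1)n_0}$ are not flat. Then
$$0\le\rho_{qn_0}\le q/2+C_0q'-(q-q').$$
Hence $q'\ge q/(2C_0+2)$, whatever the future is.

Define stopping times $t_1<t_2<\cdots$ as follows: $t_1$ is the first $n\ge0$
for which $\gamma_n$ is not flat, and $t_{i+1}$ is the first such
$n\ge t_i+n_1$. At least $q'/n_1$ of them are smaller than $qn_0$. The event
that $t_i+n_1$ is a tame time is determined by time $t_{i+1}$. By
Lemma~\ref{l.nonflat}, it has probability at least $p$ given $\cF_{t_i}$.
Therefore
\begin{equation}\label{e.first}
\PP_{a_0}\big(\text{no tame time in }[1,qn_0+n_1]\big)
\le(1-p)^{q/((2C_0+2)n_1)}.
\end{equation}
So there is almost surely a positive tame time. Applying this to all iterates of
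$\gamma$, with the help of (G1), we obtain (1).

If $\gamma$ is $K$-tame, then \eqref{e.first} holds for all $q\ge2\log K$. So
the probability that $[1,m]$ contains no tame time is at most $Ce^{-cm}$, with
constants independent of $\xi$ and $\gamma$. If $[n,n+t]$ contains no tame time,
there is a last tame time $i\in[0,n)$, since $0$ is tame. Conditioning on
$\cF_i$ and using (G1), we bound the probability in (2) by
$\sum_{i<n}GCe^{-c(n+t-i)}=O(e^{-ct})$. \qed

\section{The trapped plane fields}\label{s.trap}

From now on $A$ satisfies the hypotheses of Theorem~\ref{t.B}, and
$\Lambda:=\Lambda(A)$. By \eqref{e.r}, for $0\le j<d$ the cocycles
$\wedge^{j+1}A$ and $\wedge^jA\otimes\wedge^{j+1}A$ satisfy \eqref{e.bunch}. The
word ``tame'' refers to the constant $K$ which Proposition~\ref{p.tame} attaches
to the cocycle under consideration.

\subsection{A zero--one law}
A \emph{$j$-plane field over $\xi$} is a $C^{r-1,1}$ family of $j$-dimensional
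subspaces $F(z)\subset V_{\iota_\xi(z)}$, $z\in\D$. Since $\D$ is contractible,
these are exactly the fields defined by nowhere vanishing sections of
$\wedge^jV$ with decomposable values. Iterating such a section defines the
iterates $F_n$.

\begin{definition}
A plane field $F$ over $\xi$ is \emph{trapped} if the event
$$\mathcal T(\xi,F):=\{\omega:F(z(\xi,\omega))\subset\cS(\pi(\xi,\omega))\}$$
has probability one.
\end{definition}

By invariance of $\cS$,
\begin{equation}\label{e.inv}
\omega\in\mathcal T(\xi,F)\iff\sigma^n\omega\in\mathcal T(\xi_n,F_n).
\end{equation}
With (G1), this shows that every iterate of a trapped field is trapped.

\begin{lemma}\label{l.closed}
Let $F^k$ be plane fields over $\xi^k$. Suppose that $\xi^k\to\xi$ and that
$F^k$ converges uniformly to a plane field $F$ over $\xi$. If the probability of
$\mathcal T(\xi^k,F^k)$ tends to $1$, then $F$ is trapped.
\end{lemma}

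\begin{proof}
For large $k$, the pasts $\xi^k$ and $\xi$ end with the same symbol. Almost every
$\omega$ belongs to infinitely many of the events $\mathcal T(\xi^k,F^k)$. By
Lemma~\ref{l.stable}, for almost every $\omega$ the inclusion
$F^k(z(\xi^k,\omega))\subset\cS(\pi(\xi^k,\omega))$ passes to the limit.
\end{proof}

Let $j$ be the largest dimension of a trapped plane field, over all pasts. The
zero field is trapped and $\cS\ne V$ at regular points, so $0\le j<d$. We keep
this value of $j$ until the end of Section~\ref{s.proof}.

\begin{proposition}\label{p.zero}
For every $\xi$ and every $(j+1)$-plane field $F$ over $\xi$, the event
$\mathcal T(\xi,F)$ has probability zero.
\end{proposition}

\begin{proof}
Suppose not, and let $\gamma$ be a nowhere vanishing section of $\wedge^{j+1}V$
which defines $F$. By the martingale convergence theorem and
Proposition~\ref{p.tame}(1), there is a future along which
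$\PP(\mathcal T(\xi,F)\mid\cF_n)\to1$ and which has infinitely many tame times.
By \eqref{e.inv} and (G1), the $\PP_{a_n}$-probability of
$\mathcal T(\xi_n,F_n)$ tends to $1$.

At tame times, the sections $\gamma_n/\|\gamma_n\|$ have size $1$ and modulus at
least $1/K$. Along a subsequence, the pasts $\xi_n$ converge, and these sections
converge uniformly to a nowhere vanishing section with decomposable values. By
Lemma~\ref{l.closed}, the limit defines a trapped $(j+1)$-plane field. This
contradicts the choice of $j$.
\end{proof}

\subsection{Growth in the quotient}
A \emph{flag field} is a nowhere vanishing section $\Phi$ of
$\wedge^jV\otimes\wedge^{j+1}V$ all of whose values have the form
$$(u_1\wedge\dots\wedge u_j)\otimes(u_1\wedge\dots\wedge u_j\wedge u).$$
These tensors form the cone over a smoothly embedded flag manifold. So $\Phi$
determines plane fields $F\subset F'$ of dimensions $j$ and $j+1$. We iterate
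flag fields by the cocycle $\wedge^jA\otimes\wedge^{j+1}A$.

Let $\cX$ be the set of pairs $(\xi,\Phi)$ where $\Phi$ is a tame flag field over
$\xi$, $\max|\Phi|=1$, and the smaller field $F$ is trapped. We give it the
topology of convergence of $\xi$ and uniform convergence of $\Phi$.

\begin{lemma}\label{l.X}
The space $\cX$ is compact and not empty. If $(\xi,\Phi)\in\cX$ and $n$ is a tame
time, then $(\xi_n,\Phi_n/\max|\Phi_n|)\in\cX$.
\end{lemma}

\begin{proof}
The elements of $\cX$ satisfy $\|\Phi\|\le K$ and $|\Phi|\ge1/K$. Tameness and
the form of the values pass to uniform limits. So does trapping, by
Lemma~\ref{l.closed}. Hence $\cX$ is compact. The last assertion holds because
iterates of trapped fields are trapped.

Take a trapped $j$-plane field $F$. As $j<d$ and $\D$ is contractible, there is
a section $u$ of $V$ with $u(z)\notin F(z)$ for all $z$. The pair
$F\subset F\oplus\R u$ is given by a flag field. By
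Proposition~\ref{p.tame}(1) one of its iterates is tame, and after normalization
this iterate belongs to $\cX$.
\end{proof}

For a flag field $\Phi$ over $\xi$ and a future $\omega$, the map $A^n(x_0)$
induces an isomorphism of lines
$$F'(z_0)/F(z_0)\longrightarrow F'_n(z_n)/F_n(z_n).$$
Let $\chi_n(\xi,\Phi,\omega)$ be the logarithm of its norm, for the quotient
norms. It is continuous in $(\xi,\Phi,\omega)$ and does not change when $\Phi$
is multiplied by a constant. It satisfies
\begin{equation}\label{e.chi}
\begin{gathered}
\chi_{k+n}(\xi,\Phi,\omega)=\chi_k(\xi,\Phi,\omega)
+\chi_n(\xi_k,\Phi_k,\sigma^k\omega),\\
|\chi_n|\le n\log\Lambda,\qquad\chi_n\le\log\|A^n(x_0)\|.
\end{gathered}
\end{equation}

\begin{proposition}\label{p.growth}
For every $\delta>0$ and $N_-\ge1$, there are $N_+$ and an integer-valued
function $N\colon\cX\to[N_-,N_+]$ such that for every $(\xi,\Phi)\in\cX$,
$$\EE\,\big|\chi_N(\xi,\Phi,\cdot)-\lambda_1N\big|\le\delta N,
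\qquad\text{where }N=N(\xi,\Phi).$$
\end{proposition}

\begin{proof}
Fix $(\xi,\Phi)\in\cX$. Almost surely $x_0$ is regular and
$F(z_0)\subset\cS(x_0)$. By Proposition~\ref{p.zero}, there is almost surely a
unit vector $u\in F'(z_0)\setminus\cS(x_0)$. Then
$$
e^{\chi_n}=\frac{\dist(A^n(x_0)u,A^n(x_0)F(z_0))}{\dist(u,F(z_0))}
\ge\dist\big(A^n(x_0)u,A^n(x_0)\cS(x_0)\big).
$$
By \eqref{e.quot} and \eqref{e.chi}, $\chi_n/n\to\lambda_1$ almost surely and in
$L^1$. So $\EE|\chi_N-\lambda_1N|<\delta N$ for some $N\ge N_-$. For a fixed $N$,
this inequality defines an open subset of $\cX$. Finitely many of these subsets
cover $\cX$.
\end{proof}

\section{Proof of the main theorem}\label{s.proof}

We prove Theorem~\ref{t.B}. By Lemma~\ref{l.upper}, only the deviations below
$\lambda_1$ remain. Fix $\eps>0$ and one element $(\xi,\Phi)\in\cX$. In Steps
1--4 we estimate $\|A^n(x_k)\|$ with constants which do not depend on $k\ge0$.

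\subsection*{Step 1 (Choice of the parameters)}
Let $\tau$ be a stopping time whose values are tame times for $\Phi$, and let
$N\ge0$ be an $\cF_\tau$-measurable integer. Let $W\ge0$ be the delay from
$\tau+N$ to the first tame time which is $\ge\tau+N$. By
Proposition~\ref{p.tame}(2) and (G1), there are $c_1>0$ and $C_1>1$, independent
of $\tau$ and $N$, such that
\begin{equation}\label{e.wait}
\EE(e^{c_1W}\mid\cF_\tau)\le C_1.
\end{equation}
We now choose, in this order:
\begin{itemize}
\item[--] $\delta:=\eps/(2G)$, and an integer $N_-\ge2/\eps$ with
$\log C_1\le c_1\eps N_-/2$;
\item[--] the number $N_+$ and the function $N$ of Proposition~\ref{p.growth};
\item[--] an integer $m\ge1$ such that, for every element of $\cX$ and every
$n\le N_+$, the function $\chi_n$ varies by at most $1$ among futures which
agree up to the coordinate $m$. It exists by uniform continuity.
\end{itemize}

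\subsection*{Step 2 (Windows and waiting periods)}
Fix $k\ge0$ and $n\ge1$. Let $\tau_0$ be the first tame time $\ge k$. Given
$\tau_i$, let $X_i\in\cX$ be the normalized iterate of $(\xi,\Phi)$ at time
$\tau_i$, let $N_i:=N(X_i)$, and let $\tau_{i+1}$ be the first tame time
$\ge\tau_i+N_i$. These stopping times are almost surely finite.

We call $[\tau_i,\tau_i+N_i)$ the $i$-th \emph{window}. It is preceded by a
\emph{waiting period} of length $W_i$, where
$$W_0:=\tau_0-k,\qquad W_{i+1}:=\tau_{i+1}-\tau_i-N_i.$$
Let $I$ be the number of windows contained in $[k,k+n)$. Then
$$I\le I_*:=\lfloor n/N_-\rfloor,\qquad\sum_{i<I}N_i\le n.$$
The rest of $[k,k+n)$ has length at most $W_0+\dots+W_{I_*}+N_+$.

\subsection*{Step 3 (The waiting periods are short)}
Each $W_i$ is $\cF_{\tau_i}$-measurable. Applying \eqref{e.wait} repeatedly, and
then Markov's inequality, we get
\begin{equation}\label{e.W}
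\PP_{a_0}\Big(\sum_{i\le I_*}W_i>\eps n\Big)\le C_1^{I_*+1}e^{-c_1\eps n}
\le C_1e^{-c_1\eps n/2}.
\end{equation}

\subsection*{Step 4 (The windows have the expected growth)}
Let $Y_i$ be the maximum of $|\chi_{N_i}(X_i,\omega')-\lambda_1N_i|$ over the
futures $\omega'$ which agree with $\sigma^{\tau_i}\omega$ up to the coordinate
$m$. Then $0\le Y_i\le2N_+\log\Lambda$. By (G1) and Step 1,
$$\EE(Y_i\mid\cF_{\tau_i})\le G\delta N_i+1\le\eps N_i.$$
Since $\tau_{i+m}\ge\tau_i+m$, the variable $Y_i-\eps N_i$ is
$\cF_{\tau_{i+m}}$-measurable. So along each residue class of $i$ modulo $m$,
these variables are bounded supermartingale differences.

By the Azuma--Hoeffding inequality, a given partial sum of at most $n$ terms in
one class exceeds $\eps n/m$ with probability at most $e^{-cn}$. Summing over
the $m$ classes and over the number of terms, we obtain
\begin{equation}\label{e.Y}
\PP_{a_0}\Big(\sum_{i<I}Y_i>2\eps n\Big)\le mn\,e^{-cn}.
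\end{equation}
Outside the events in \eqref{e.W} and \eqref{e.Y}, the relations \eqref{e.chi}
give
$$
\log\|A^n(x_k)\|\ge\chi_{k+n}-\chi_k
\ge\lambda_1n-2\eps n-2(\eps n+N_+)\log\Lambda.
$$
Let $\eps':=(2+4\log\Lambda)\eps$ and
$U_n:=\{x\in M:\|A^n(x)\|<e^{(\lambda_1-\eps')n}\}$. We have proved that
\begin{equation}\label{e.plaque}
\PP_{a_0}(x_k\in U_n)\le Ce^{-cn}
\qquad\text{for all }k\ge0\text{ and }n\ge N_+/\eps.
\end{equation}

\subsection*{Step 5 (Completion of the proof)}
The set $U_n$ is open. By Lemma~\ref{l.stable}(2), the orbit $(x_k)$ almost
surely equidistributes to $\mu$. Fatou's lemma and \eqref{e.plaque} give
$$
\mu(U_n)\le\liminf_{q\to\infty}\frac1q\sum_{k<q}\PP_{a_0}(x_k\in U_n)
\le Ce^{-cn}
$$
for $n\ge N_+/\eps$. Smaller values of $n$ are absorbed in $C$. Since $\eps'$ can
be made arbitrarily small, this proves Theorem~\ref{t.B}, and hence
Theorem~\ref{t.A}. \qed

\section{Supplements}\label{s.supp}

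It remains to prove Theorem~\ref{t.C}. We write the proof on the whole line. On
the half-line one considers only positive sites and takes $n_-=1$ in Step 2. We
view $x$ as the image under $\pi$ of a point of $(\Sigma,\hmu)$.

\subsection{Good sites}\label{ss.energies}
A solution of $H_x\psi=E\psi$ gives vectors $\Psi(n):=(\psi(n),\psi(n-1))$ with
$\Psi(n+1)=A_E(f^nx)\Psi(n)$. For $y\in M$ and $\ell\ge1$, put
$B_1:=A_E^\ell(y)$, $B_2:=A_E^\ell(f^\ell y)$ and
$$g_\ell(E,y):=\min_{|u|=1}\max\big(|B_1^{-1}u|,|B_2u|\big).$$
Let $(u,u^\perp)$ be an orthonormal basis. Since $\det B_1=1$, we have
$|B_1^*u^\perp|=|B_1^{-1}u|$. Inserting the projections on $u$ and $u^\perp$
between $B_2$ and $B_1$ gives
$\|B_2B_1\|\le|B_2u|\,\|B_1\|+\|B_2\|\,|B_1^{-1}u|$. Thus
\begin{equation}\label{e.g}
g_\ell(E,y)\ge\frac{\|B_2B_1\|}{\|B_1\|+\|B_2\|}.
\end{equation}

For a rational $\beta>0$ and an integer $q\ge1$, let
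$$
\cK(\beta,q):=\Big\{E\in[-q,q]:\ \mu\{g_\ell(E,\cdot)<e^{\beta\ell}+2\}
\le e^{-\ell/q}\text{ for all }\ell\ge q\Big\}.
$$
By Theorem~\ref{t.A} and \eqref{e.g}, every $E$ with $L(E)>\beta$ belongs to
$\cK(\beta,q)$ for some $q$. There are countably many such sets, and they do not
depend on $x$. This is why no uniformity in $E$ is needed. The decay asserted in
Theorem~\ref{t.C} reduces to the following statement.

\begin{proposition}\label{p.loc}
Fix $\cK=\cK(\beta,q)$. For almost every $x$ and every $E\in\cK$, every
polynomially bounded solution of $H_x\psi=E\psi$ satisfies
$\limsup_{|n|\to\infty}\frac1{|n|}\log|\Psi(n)|\le-\beta$.
\end{proposition}

Call the site $n$ \emph{$(\ell,E)$-good} if
$g_\ell(E,f^{n-\ell}x)\ge e^{\beta\ell}$. At such a site every solution with
energy $E$ satisfies
\begin{equation}\label{e.good}
|\Psi(n)|\le e^{-\beta\ell}\max\big(|\Psi(n-\ell)|,|\Psi(n+\ell)|\big).
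\end{equation}

The function $g_\ell$ is $e^{C\ell}$-Lipschitz in $E\in[-q,q]$ and in $y$, and
$\pi$ is H\"older. So there is $C_2$ such that $g_\ell(E,f^{n-\ell}x)$ changes
by at most $1$ if $E$ moves by at most $e^{-C_2\ell}$. We choose it so that the
same is true if the symbols outside $[n-C_2\ell,n+C_2\ell]$ are modified.

For $E'\in\cK$ and $\ell\ge q$, let $\mathcal B(n,\ell,E')$ be the union of the
cylinders on these coordinates which contain a point with
$g_\ell(E',f^{n-\ell}x)<e^{\beta\ell}+1$. Then:
\begin{enumerate}[\quad(B1)]
\item $\hmu(\mathcal B(n,\ell,E'))\le e^{-\ell/q}$;
\item outside $\mathcal B(n,\ell,E')$, the site $n$ is $(\ell,E)$-good for every
$E\in\cK$ with $|E-E'|\le e^{-C_2\ell}$.
\end{enumerate}

\subsection{Proof of Proposition~\ref{p.loc}}

\subsection*{Step 1 (Good sites for all energies)}
Choose an $e^{-C_2\ell}$-dense subset of $\cK$ with at most $Ce^{C_2\ell}$
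elements. For $E'$ in this subset and $\ell$ large, the events
$\mathcal B(i\ell^2,\ell,E')$, $1\le i\le\ell$, depend on disjoint intervals of
coordinates. By (B1) and (G2), they all occur with probability at most
$(Ge^{-\ell/q})^\ell$. The same holds for the sites $-i\ell^2$.

Now $\sum_\ell e^{C_2\ell}(Ge^{-\ell/q})^\ell<\infty$. By (B2) and the
Borel--Cantelli lemma, almost surely the following holds for all large $\ell$.
For every $E\in\cK$ there are $(\ell,E)$-good sites
$$n_-\in[-\ell^3,-\ell^2],\qquad n_+\in[\ell^2,\ell^3].$$

\subsection*{Step 2 (The energy is close to a finite set)}
Let $\psi\ne0$ be a polynomially bounded solution with energy $E\in\cK$,
normalized by $|\Psi(1)|=1$. By \eqref{e.good},
$|\Psi(n_\pm)|\le C\ell^Ce^{-\beta\ell}$. The restriction of $\psi$ to
$[n_-,n_+-1]$ has norm at least $1$. It solves the eigenvalue equation for the
restriction of $H_x$ to this interval, up to the two boundary terms
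$\psi(n_--1)$ and $\psi(n_+)$. So for large $\ell$,
\begin{equation}\label{e.close}
\dist(E,\mathcal E_\ell(x))\le e^{-\beta\ell/2},
\end{equation}
where $\mathcal E_\ell(x)$ is the set of eigenvalues of the restrictions of $H_x$
to all subintervals of $[-\ell^3,\ell^3]$. This set has at most $C\ell^9$
elements.

On a cylinder $\mathcal C$ with coordinates $[-2\ell^3,2\ell^3]$, the potential
on $[-\ell^3,\ell^3]$ varies by at most $Ce^{-c\ell^3}$, and so do these
eigenvalues. Fix a point $x_{\mathcal C}\in\pi(\mathcal C)$. For each element of
$\mathcal E_\ell(x_{\mathcal C})$, choose a point of $\cK$ within distance
$2e^{-\beta\ell/2}$ of it, if there is one. We obtain a set
$\mathcal D(\mathcal C)\subset\cK$ with at most $C\ell^9$ elements, which depends
only on $\mathcal C$. If $\mathcal C$ is the cylinder of $x$ and $\ell$ is
large, \eqref{e.close} gives
\begin{equation}\label{e.D}
\dist(E,\mathcal D(\mathcal C))\le4e^{-\beta\ell/2}.
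\end{equation}

\subsection*{Step 3 (No resonance far from the origin)}
Let $k:=\lfloor\sqrt\ell\rfloor$. For large $\ell$ and
$3\ell^3\le|n|\le\ell^5$, the event $\mathcal B(n,k,E')$ depends on coordinates
which lie on one side of $[-2\ell^3,2\ell^3]$. Condition on $\mathcal C$. By (B1)
and (G2), the probability that this event occurs for some such $n$ and some
$E'\in\mathcal D(\mathcal C)$ is at most $C\ell^{14}e^{-k/q}$.

This bound is summable in $\ell$, so almost surely none of these events occurs
for large $\ell$. Note that the exceptional set depends neither on $E$ nor on
$\psi$. For large $\ell$ we have $4e^{-\beta\ell/2}\le e^{-C_2k}$. By
\eqref{e.D} and (B2), every site with $3\ell^3\le|n|\le\ell^5$ is then
$(k,E)$-good.

\subsection*{Step 4 (Exponential decay)}
Given $n$ with $|n|$ large, choose $\ell$ with $\ell^4\le|n|<(\ell+1)^4$.
Starting from $n$, we can apply \eqref{e.good} at scale $k$ at least
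$(|n|-3\ell^3)/k-1$ times without leaving the region of Step 3. Since $\psi$ is
polynomially bounded,
$$|\Psi(n)|\le C|n|^Ce^{-\beta(|n|-3\ell^3-k)}=e^{-\beta|n|+o(|n|)}.$$
This proves Proposition~\ref{p.loc}. \qed

\subsection{End of the proof of Theorem~\ref{t.C}}
By Schnol's theorem \cite{DF}, the spectral measures of $H_x$ are carried by the
energies which admit a non-zero polynomially bounded solution. For almost every
$x$, we have shown that each such energy with $L(E)>0$ is an eigenvalue. There
are only countably many eigenvalues, so the spectrum in $\{L>0\}$ is pure point.
\qed

\end{document}
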